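\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Crt}{\mathrm{Crt}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\uth}{u_{\mathrm{th}}}
\newcommand{\indic}{\mathbf{1}}
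\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Fluctuations of the complexity of spherical pure $p$-spin models]{Concentration and Gaussian fluctuations of the complexity of spherical pure $p$-spin models for all $p\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $p\geq3$, we prove that the number of critical points of the spherical pure $p$-spin Hamiltonian with energy in a Borel set, divided by its mean, converges to $1$ in $L^2$ if and only if the mean diverges. The set may depend on the dimension $N$. This settles a conjecture of Subag and Zeitouni, who treated half-lines for $p\geq32$. We also find the exact asymptotics of the variance and prove a central limit theorem, both for the critical points below any level above the ground state and for the critical points of any given index.
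\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $p\geq3$ and let $J_{i_1,\ldots,i_p}$ be independent standard Gaussian variables. The spherical \emph{pure} $p$-spin model of Crisanti and Sommers \cite{CS} is the random function
\[
H_N(\bs):=N^{-\frac{p-1}{2}}\sum_{i_1,\ldots,i_p=1}^N J_{i_1,\ldots,i_p}\sigma_{i_1}\cdots\sigma_{i_p}
\]
on the sphere of radius $\sqrt N$ in $\R^N$. For a Borel set $B\subset\R$, write $\Crt_N(B)$ for the number of its critical points $\bs$ with $H_N(\bs)/N\in B$, and $\Crt_{N,k}(B)$ for the number of those which have index $k$. Set
\[
E_\infty:=2\sqrt{\frac{p-1}{p}},\qquad b:=\frac{p-2}{4(p-1)}.
\]
Auffinger, Ben Arous and \v{C}ern\'y \cite[Theorem 2.8]{ABC} showed that
\begin{equation}\label{eq:complexity}
\lim_{N\to\infty}\frac1N\log\E\Crt_N((-\infty,u))=\Theta_p(u),
\end{equation}
where $\Theta_p(u)=\frac12\log(p-1)$ for $u\in[0,\infty]$ and
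\[
\Theta_p(u)=\frac12\log(p-1)-bu^2-\frac{2}{E_\infty^2}\int_u^0\sqrt{(z^2-E_\infty^2)_+}\,dz\qquad\text{for }u\leq0.
\]
Define $E_0>E_\infty$ by $\Theta_p(-E_0)=0$. The limiting ground-state energy is $-E_0$ \cite{ABC,2nd}.

To know that \eqref{eq:complexity} describes a typical Hamiltonian, one needs the count to concentrate. Subag \cite{2nd} proved that $\Crt_N((-\infty,u))/\E\Crt_N((-\infty,u))\to1$ in $L^2$ when $u\in(-E_0,-E_\infty)$. Subag and Zeitouni \cite{SZ} proved this for $u>-E_\infty$ when $p\geq32$, and conjectured that $p\geq3$ suffices. These are also the ranges recorded in the recent survey \cite{survey}. Our first result proves the conjecture, for arbitrary sets of energies and with the optimal rate.

\begin{thm}\label{thm:main}
Let $p\geq3$, and set $a_p=p-2$ for odd $p$ and $a_p=(p-2)/2$ for even $p$. There are $C,c>0$ such that for large $N$ and every Borel set $B$ with $\E\Crt_N(B)\geq\frac12$,
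\begin{equation}\label{eq:main}
\frac{1}{\E\Crt_N(B)}-e^{-cN}\leq\frac{\E\{(\Crt_N(B))^2\}}{(\E\Crt_N(B))^2}-1\leq\frac{C}{\E\Crt_N(B)}+\frac{C}{N^{a_p}}.
\end{equation}
Consequently, for Borel sets $B_N$ of positive Lebesgue measure,
\[
\frac{\Crt_N(B_N)}{\E\Crt_N(B_N)}\to1\ \text{ in }L^2\qquad\text{if and only if}\qquad\E\Crt_N(B_N)\to\infty.
\]
\end{thm}

In view of \eqref{eq:complexity}, the following is immediate.

\begin{cor}\label{cor:main}
Let $p\geq3$ and $u\in(-E_0,\infty]$. Then $\Crt_N((-\infty,u))/\E\Crt_N((-\infty,u))\to1$ in $L^2$, and $\frac1N\log\Crt_N((-\infty,u))\to\Theta_p(u)$ in probability.
\end{cor}

Next we determine the fluctuations. For $\ell=p-2j$, with $0\leq j\leq p/2$ an integer, define
\[
c_\ell(v,w):=\frac{p!}{2^jj!\sqrt{2\cdot\ell!}}\left[\Big(v-\frac{p-\ell}{p}w\Big)^2-\frac{\ell}{p}+(1-vw)\frac{\ell(\ell-1)}{p(p-1)}\right],\qquad
\mathcal V_p(v,w):=\sum_\ell c_\ell(v,w)^2.
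\]

\begin{thm}\label{thm:clt}
Let $p\geq3$ and $u\in(-E_0,\infty]$. Set $v=\min\{u,0\}$, $w=v+\Theta_p'(v)$ and $Y_N=\Crt_N((-\infty,u))$. Then $\mathcal V_p(v,w)>0$ and, as $N\to\infty$,
\[
\frac{\Var Y_N}{(\E Y_N)^2}\sim\frac{\mathcal V_p(v,w)}{N^{p-2}}+
\begin{cases}
(p-1)!!\,\Theta_p'(u)^2\,N^{1-p/2}&\text{if $p$ is even and }u<0,\\
(p-1)!!\,\frac{4b}{\pi}\,N^{-p/2}&\text{if $p$ is even and }u=0,\\
0&\text{otherwise.}
\end{cases}
\]
Moreover, $(Y_N-\E Y_N)/\sqrt{\Var Y_N}$ converges in law to a standard Gaussian variable.
\end{thm}

For example, when $p=3$ the total number of critical points has relative variance $(1+o(1))/(2N)$. The last result covers local minima and saddles of any index, bounded or not. To leading order, all these counts fluctuate together.

\begin{thm}\label{thm:index}
Let $p\geq3$ and let $k=k_N\in\{0,\ldots,N-1\}$ be such that $k/N$ converges. Define $v\in[-E_\infty,E_\infty]$ by $\frac{2}{\pi E_\infty^2}\int_{-E_\infty}^v\sqrt{E_\infty^2-z^2}\,dz=\lim k/N$. Then, in $L^2$,
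\[
\frac{\Crt_{N,k}(\R)}{\E\Crt_{N,k}(\R)}-1=\Big(1-\frac{v^2}{p}\Big)\left(\frac{\Crt_N(\R)}{\E\Crt_N(\R)}-1\right)+o\big(N^{1-p/2}\big).
\]
In particular, $N^{p/2-1}$ times the left-hand side converges in law to a centered Gaussian variable of variance $(1-v^2/p)^2\,\mathcal V_p(0,0)>0$.
\end{thm}

The condition $p\geq32$ in \cite{SZ} comes from treating two correlated Hessians as a perturbation of independent ones. For $p=3$ the perturbation is not small, since the Hessians at two orthogonal points share a column. We expand the count in Wiener chaos instead. Each chaos component is an orthogonally invariant tensor, and such a tensor has little weight along any fixed direction (Lemma \ref{lem:invariant}). This fact disposes of the shared column, and it also shows that the first two chaoses dominate.

Let us mention further related work. For the pure models, the lowest critical values converge to a Poisson process \cite{extremal}. Auffinger and Gold \cite{AG} matched the moments at exponential scale for saddles of fixed index at energies below $-E_\infty$. Such a joint constraint on index and energy is not covered by our theorems. For mixed models, the mean complexity was computed in \cite{ABA}, and second moments were studied at exponential scale in \cite{BSZ,BS}. Concentration was proved for equilibria of non-relaxational dynamics by Kivimae \cite{Kivimae}, and for zeros of random polynomial systems by Subag \cite{systems}. For the mean complexity with non-Gaussian disorder, see \cite{CLS,KM}.

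As for the method, our treatment of large overlaps refines that of \cite{2nd} and uses its exponential estimates. Chaos expansions are a standard tool for counting critical points in fixed dimension, see e.g.\ \cite{Nicolaescu}. The normalized count is the likelihood ratio of a model with a planted critical point, and orthogonal invariance was used to study low-degree likelihood ratios of tensor models by Kunisky, Moore and Wein \cite{KMW}. The recursion in Section \ref{sec:low} is a form of the loop equations of random matrix theory.

\section{Proofs}

In Sections \ref{sec:KR} and \ref{sec:large} we recall the Kac-Rice formulas and discard large overlaps and energies. The chaos expansion is set up in Section \ref{sec:chaos}. We control its high degrees in Section \ref{sec:small}, through an analysis of small overlaps, and its low degrees in Section \ref{sec:low}. Theorem \ref{thm:main} is proved in Section \ref{sec:pfmain}. We compute the first two chaoses in Section \ref{sec:two}, and then prove Theorems \ref{thm:clt} and \ref{thm:index}.

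Throughout,
\[
n:=N-1,\qquad\kappa:=\sqrt{\frac{p}{2(p-1)}}=\frac{\sqrt2}{E_\infty},\qquad\uth:=\sqrt{\frac{\log(p-1)}{2b}}.
\]
By \cite[Lemma 7]{2nd}, $\uth>E_0$, and we fix $\bar E:=(E_0+\uth)/2$. Unless stated otherwise, the constants $C,c>0$ depend only on $p$, and they may change from line to line. We always take $N$ large, uniformly in the set $B$.

We write $\|\cdot\|$ for the Euclidean norm of a tensor and for the Gaussian $L^2$ norm of a function. A GOE matrix $W_m$ is a standard Gaussian vector in the space of symmetric $m\times m$ matrices, so its entries have variance $1$ on the diagonal and $1/2$ off it. We denote by $\gamma$ the standard Gaussian density and by $\He_i$ the monic Hermite polynomials. Recall that $|\He_i(t)|\leq(|t|+\sqrt i)^i$ and that, for $0\leq\tau<1$,
\[
\cM(\tau,t):=\sum_{i\geq0}\tau^i\frac{\He_i(t)^2}{i!}=(1-\tau^2)^{-1/2}e^{\tau t^2/(1+\tau)}.
\]

\subsection{Kac-Rice formulas}\label{sec:KR}

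The symmetrization $\bJ$ of $(J_{i_1,\ldots,i_p})$ is a standard Gaussian vector in the space $\cH\subset(\R^N)^{\otimes p}$ of symmetric tensors. We work with $f(\bx):=\langle\bJ,\bx^{\otimes p}\rangle=N^{-1/2}H_N(\sqrt N\bx)$ on the unit sphere, whose uniform probability measure we denote by $d\bx$. Define
\[
U_\bx:=f(\bx),\qquad g_\bx:=\sqrt p\,\bJ[\bx^{\otimes(p-1)},\cdot\,]\big|_{\bx^\perp},\qquad W_\bx:=\tbinom p2^{1/2}\bJ[\bx^{\otimes(p-2)},\cdot\,,\cdot\,]\big|_{\bx^\perp}.
\]
We drop the subscript when there is only one point. These are orthonormal coordinates for the components of $\bJ$ with exactly $p$, $p-1$ and $p-2$ slots along $\bx$. Hence they are independent and standard, $W$ is an $n\times n$ GOE matrix, and
\begin{equation}\label{eq:jet}
\nabla f(\bx)=\sqrt p\,g,\qquad\nabla^2f(\bx)=\frac p\kappa\,(W-\kappa UI).
\end{equation}

For $\cI\subset\{0,\ldots,n\}$, let $Y=Y(B,\cI):=\sum_{k\in\cI}\Crt_{N,k}(B)$. Almost surely $f$ is a Morse function, so $Y\leq p^{N+1}$ by B\'ezout's theorem. Assuming $\E Y>0$, set $X:=Y/\E Y$ and
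\[
\chi(A):=|\det A|\,\indic\{\mathrm{index}(A)\in\cI\},\qquad F_t(W):=\cZ^{-1}\chi(W-\kappa tI)\,\indic\{t\in\sqrt NB\},
\]
where $\cZ$ is chosen so that $\E F_U(W)=1$. The function $\chi$ is locally Lipschitz, because the determinant vanishes wherever the index changes.

Let $\P_\bx$ be the law on $\cH$ under which $g=0$, the pair $(U,W)$ has density $F_U(W)$ relative to its Gaussian law, and the other coordinates are independent and standard. The Kac-Rice formula with weights \cite[Chapter 6]{AW} says that for any polynomial $P$,
\begin{equation}\label{eq:KR1}
\E\{XP(\bJ)\}=\int\E_\bx P(\bJ)\,d\bx.
\end{equation}

Now let $\bx\cdot\by=r\in(-1,1)$. Write $\E^{r,t,t'}$ for expectation given $(U_\bx,g_\bx,U_\by,g_\by)=(t,0,t',0)$. Let $q_r(t,t')$ be the density of this vector at that point, divided by the standard Gaussian density there. The conditional law is described in Appendix \ref{sec:app}. For functions $P,P'$ of a symmetric matrix which are invariant under orthogonal conjugation, set
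\[
\cB_{r,t,t'}(P,P'):=q_r(t,t')\,\E^{r,t,t'}\{P(W_\bx)P'(W_\by)\}.
\]
For $I_R\subset(-1,1)$, let $[Y,I_R]_2$ be the number of ordered pairs of points counted by $Y$ whose overlap $\bx\cdot\by$ lies in $I_R$. The Kac-Rice formula for pairs (see \cite[Chapter 6]{AW} and \cite[Lemma 4]{2nd}) reads
\begin{equation}\label{eq:KR2}
\frac{\E[Y,I_R]_2}{(\E Y)^2}=\int_{I_R}\pi_N(dr)\iint\cB_{r,t,t'}(F_t,F_{t'})\,\gamma(t)\gamma(t')\,dt\,dt'.
\end{equation}
Here $\pi_N$ is the law of the overlap of two independent uniform points. Its density is at most $C\sqrt N(1-r^2)^{(N-3)/2}$.

Let $\lambda_0\leq\cdots\leq\lambda_{N-1}$ be the eigenvalues of $W_N/(\kappa\sqrt N)$. By \cite[Theorem 2.1]{ABC},
\begin{equation}\label{eq:ABCk}
\E\Crt_{N,k}(B)=2\sqrt{2/p}\,(p-1)^{N/2}\,\E\big\{e^{-bN\lambda_k^2}\indic\{\lambda_k\in B\}\big\}.
\end{equation}
Let $\varrho_N$ be the one-point function of the eigenvalues of $W_N$, of total mass $N$, and let $D_m(z):=\E|\det(W_m-zI)|$. Then $\E\Crt_N(B)=\int_{\sqrt NB}\nu(t)\,dt$, where, for some constant $C_N$,
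\begin{equation}\label{eq:nu}
\nu(t)=C_ND_n(\kappa t)\gamma(t)=2\kappa\sqrt{2/p}\,(p-1)^{N/2}e^{-bt^2}\varrho_N(\kappa t)\leq CNe^{b(N\uth^2-t^2)}.
\end{equation}
The last step uses Wegner's bound $\varrho_N\leq N$ \cite{Wegner}.

We need two estimates on determinants which are uniform in the shift.

\begin{lem}\label{lem:det}
For all $n\geq3$ and $z\in\R$,
\begin{align}
\|\det(W_{n-j}-zI)\|&\leq Cn^{3/2}D_n(z),\qquad j=0,1,2,\label{eq:det2}\\
|D_n'(z)|&\leq C(\sqrt n+|z|)D_n(z).\label{eq:detder}
\end{align}
\end{lem}

\begin{proof}
The determinant is affine in the last diagonal entry, so $D_m\geq\sqrt{2/\pi}\,D_{m-1}$. It is therefore enough to prove \eqref{eq:det2} for $j=0$. Set $y=\sqrt2z$ and $\Delta_m=\det(yI-\sqrt2W_m)$. Then $\E\Delta_m=\He_m(y)$ and, by \cite{Kosters},
\[
\sum_{m\geq0}\frac{\tau^m}{m!}\E\Delta_m^2=(1-\tau)^{-2}\cM(\tau,y).
\]
Comparing coefficients and using the Christoffel-Darboux formula, with all polynomials evaluated at $y$,
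\[
\E\Delta_n^2=n!\sum_{m=0}^n(n-m+1)\frac{\He_m^2}{m!}\leq(n+1)\big(\He_n^2+n^2\He_{n-1}^2-n(n-1)\He_{n-2}\He_n\big).
\]
Since $|\He_{n-j}(y)|\leq\E|\Delta_{n-j}|\leq C\E|\Delta_n|$ for $j\leq2$, this proves \eqref{eq:det2}.

Next let $A=W_n-zI$, let $A'$ be its upper-left block of size $n-1$, and let $Z/\sqrt2$ be the rest of its last column, above the diagonal. Then $Z$ is standard and
\begin{equation}\label{eq:schur}
\det A=A_{nn}\det A'-\tfrac12Z^T\adj(A')Z.
\end{equation}
By rotation invariance, $Z^T\adj(A')Z$ has the law of $\|Z\|^2\det(W_{n-2}-zI)$ with independent factors. Thus
\begin{equation}\label{eq:three}
\tfrac{n-1}{2}D_{n-2}\leq D_n+(1+|z|)D_{n-1}.
\end{equation}
Write $(a_{ij})=\adj(A)$, so that $(a_{in})_{i<n}=-\adj(A')Z/\sqrt2$. The $L^1$ and $L^2$ norms of a quadratic polynomial in $Z$ are comparable, so \eqref{eq:schur} gives $D_n\geq c\,\E\|\adj(A')\|$. By symmetry among the indices $i<n$,
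\[
\E|a_{1n}|\leq(n-1)^{-1/2}\,\E\|\adj(A')\|\leq CD_n/\sqrt n.
\]
Let $A''$ be $A$ without its first and last rows and columns. Jacobi's identity $a_{11}a_{nn}-a_{1n}^2=\det A\det A''$ implies
\[
|a_{11}|\leq|\det A\det A''|^{1/2}+|a_{1n}|+|a_{11}-a_{nn}|.
\]
A rotation by $\pi/4$ shows that $a_{11}-a_{nn}$ has the law of $2a_{1n}$. Hence $D_{n-1}\leq\sqrt{D_nD_{n-2}}+CD_n/\sqrt n$. By \eqref{eq:three}, the ratio $x=\sqrt nD_{n-1}/D_n$ therefore satisfies
\[
x\leq C\sqrt{1+(1+|z|)x/\sqrt n}+C,
\]
so $x\leq C(1+|z|/\sqrt n)$. Finally, $|D_n'|\leq\E|\tr\adj(A)|\leq nD_{n-1}$, which gives \eqref{eq:detder}.
\end{proof}

\subsection{Large overlaps and energies}\label{sec:large}

Let $\Sigma(r)$ be the covariance matrix of $(U_\bx,U_\by)$ given $g_\bx=g_\by=0$. For $\bu=(u_1,u_2)$, set
\[
\cG(r):=\Big(\frac{1-r^2}{1-r^{2p-2}}\Big)^{1/2},\qquad\Xi(r,\bu):=\log\cG(r)-\tfrac12\big\langle\bu,(\Sigma(r)^{-1}-I)\bu\big\rangle.
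\]
We use two results of Subag. By \cite[Lemma 7]{2nd}, $\Xi(r,(u,u))\leq0$ whenever $|u|\leq\uth$. By \cite[Theorem 5]{2nd}, for an open interval $B\subset(-\infty,0)$,
\begin{equation}\label{eq:subag}
\limsup_{N\to\infty}\frac1N\log\E[\Crt_N(B),(-1,1)]_2\leq\sup_{|r|<1,\ \bu\in B^2}\big\{\Theta_p(u_1)+\Theta_p(u_2)+\Xi(r,\bu)\big\}.
\end{equation}

For $r\in[0,1)$, the matrix $\Sigma(r)$ has eigenvectors $(1,\pm1)$ and eigenvalues $\Sigma_+\geq1\geq\Sigma_-$, see \eqref{eq:Sigma}. The function $\beta(r):=1-1/\Sigma_+$ extends smoothly to $[0,1]$, is positive on $(0,1]$, and has $\beta(1)=b$. The first result above and the bound $\cG^2\geq1/(p-1)$ give
\begin{equation}\label{eq:Gbeta}
\log\cG(r)\leq-\beta(r)\uth^2,\qquad\beta(r)\leq b.
\end{equation}

\begin{lem}\label{lem:large}
\textup{(i)} $\E\{(\Crt_N(\R\setminus[-\bar E,\bar E]))^2\}\leq e^{-cN}$.

\textup{(ii)} For any $\epsilon\in(0,1)$ there is $c(\epsilon)>0$ such that, for every Borel set $B\subset[-\bar E,\bar E]$,
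\[
\E[\Crt_N(B),\{\epsilon<|r|<1\}]_2\leq e^{-c(\epsilon)N}\big((\E\Crt_N(B))^2+\E\Crt_N(B)\big).
\]
\end{lem}

\begin{proof}
(i) By symmetry it is enough to treat $(-\infty,-\bar E)$. On this set $\Theta_p(u)\leq-b(u^2-\uth^2)_+$. The matrices $\Sigma(\pm r)$ have the same eigenvalues, so \eqref{eq:Gbeta} gives
\[
\Xi(r,\bu)\leq\frac{\beta(|r|)}{2}\sum_{i=1,2}(u_i^2-\uth^2)\leq-\frac12\sum_{i=1,2}\Theta_p(u_i).
\]
Thus \eqref{eq:subag} is at most $\Theta_p(-\bar E)<0$. Pairs with overlap $\pm1$ contribute at most twice the mean, which is exponentially small.

(ii) Replacing $B$ by $B\cup(-B)$ at most doubles the mean. The map $\by\mapsto-\by$ then lets us restrict to $r\in(\epsilon,1)$. Let $s=\sqrt{1-r^2}$ and $\bt=(t,t')\in(\sqrt NB)^2$. We expand along the last column as in \eqref{eq:schur}, and use \eqref{eq:det2} and \eqref{eq:neardiag}, to obtain
\[
\E^{r,t,t'}\det(W_\bx-\kappa tI)^2\leq N^Cs^2\big(1+\langle\bt,\Sigma^{-1}\bt\rangle\big)D_n(\kappa t)^2.
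\]
The analogous bound holds at $\by$. Note that $\langle\bt,\Sigma^{-1}\bt\rangle\leq CN+\frac12(\Sigma_-^{-1}-1)(t-t')^2$. By \eqref{eq:q},
\[
q_r(t,t')\,\pi_N(dr)\leq\frac{C\sqrt N\,\cG(r)^N}{s^2\sqrt{\Sigma_-}}\exp\Big\{\beta(r)\frac{t^2+t'^2}{2}-\frac14(\Sigma_-^{-1}-1)(t-t')^2\Big\}dr.
\]
By \eqref{eq:KR2}, \eqref{eq:Gbeta} and the Cauchy-Schwarz inequality, the expected number of pairs has a density in $(r,t,t')$ bounded by
\begin{equation}\label{eq:pairdensity}
\frac{N^C}{\sqrt{\Sigma_-}}\exp\Big\{\beta(r)\Big(\frac{t^2+t'^2}{2}-N\uth^2\Big)-\frac18(\Sigma_-^{-1}-1)(t-t')^2\Big\}\nu(t)\nu(t').
\end{equation}

The function $\Sigma_-$ is rational in $r$ and positive on $[0,1)$, so $\Sigma_-\geq c(1-r)^C$. For $\delta>0$ and $\epsilon<r\leq1-e^{-\delta N}$, the expression \eqref{eq:pairdensity} is therefore at most
\[
N^C\exp\Big\{C\delta N-N(\uth^2-\bar E^2)\min_{[\epsilon,1]}\beta\Big\}\nu(t)\nu(t').
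\]
For small $\delta=\delta(\epsilon)$, this range gives the first term in (ii).

For $r>1-e^{-\delta N}$, we have $|\beta(r)-b|+\Sigma_-\leq Ce^{-\delta N}$. Bounding $\nu(t')$ by \eqref{eq:nu}, we see that \eqref{eq:pairdensity} is at most
\[
\frac{N^C}{\sqrt{\Sigma_-}}\exp\Big\{C\sqrt N|t-t'|-\frac{(t-t')^2}{16\Sigma_-}\Big\}\nu(t).
\]
Its integral in $t'$ is at most $N^C\nu(t)$. This range of $r$ thus contributes at most $N^Ce^{-\delta N}\E\Crt_N(B)$.
\end{proof}

\subsection{The chaos expansion}\label{sec:chaos}

Write $X=1+\sum_{d\geq1}X_d$ for the Wiener chaos expansion of $X$ as a function of $\bJ$. We identify the $d$-th chaos isometrically with the $d$-th symmetric power of $\cH$ \cite{Janson}, and view it as a subspace of $(\R^N)^{\otimes pd}$. Since $X$ is invariant under $O(N)$, so is each tensor $X_d$. In particular, $X_d=0$ when $pd$ is odd.

For a signed measure $\psi$ on $\cH$ with finite moments, let $\psi_d$ be the element of the $d$-th chaos such that $\langle\psi_d,P\rangle=\int P\,d\psi$ for all $P$ in that chaos. Let $\psi_\bx(t,P)$ be the signed measure under which $U=t$, $g=0$, the matrix $W$ has density $P$ relative to its Gaussian law, and the other coordinates are standard. By \eqref{eq:KR1},
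\begin{equation}\label{eq:Xd}
X_d=\iint\psi_{\bx,d}(t,F_t)\,\gamma(t)\,dt\,d\bx.
\end{equation}
Since $\psi_\bx(t,P)$ is a product measure,
\begin{equation}\label{eq:product}
\psi_{\bx,d}(t,P)=\sum_{i+j+l=d}\frac{\He_i(t)\He_i(U)}{i!}\,\delta_j(g)\,P_l(W).
\end{equation}
Here $P_l$ are the chaos components of $P$, and $\delta_j$ are those of the Dirac mass at $0\in\R^n$, so that $\sum_j\tau^j\|\delta_j\|^2=\cM(\tau,0)^n$. As a tensor, the $(i,j,l)$ term has exactly $pi+(p-1)j+(p-2)l$ slots along $\bx$, and its other slots are in $\bx^\perp$.

\begin{lem}\label{lem:invariant}
Let $T\in(\R^m)^{\otimes M}$ be invariant under $O(m)$.

\textup{(i)} Let $\be$ be a unit vector, and let $\Pi$ act as $\be\be^T$ on $a$ given slots and as the identity on the others. Then $\|\Pi T\|^2\leq(a/m)^{a/2}\|T\|^2$.

\textup{(ii)} If $\mathsf c_{1i}$ denotes the contraction of slots $1$ and $i$, then $(m-M)\|T\|^2\leq\sum_{i=2}^M\|\mathsf c_{1i}T\|^2$.
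\end{lem}

\begin{proof}
(i) By invariance, we may average $\langle T,\Pi T\rangle$ over a uniform $\be$. The operator $\int(\be\be^T)^{\otimes a}d\be$ has the same norm as the integral operator on the sphere with kernel $(\be\cdot\be')^a$. By Schur's test, this norm is at most
\[
\int|e_1|^a\,d\be\leq\big((2a-1)!!/m^a\big)^{1/2}\leq(a/m)^{a/2}.
\]

(ii) This is the usual Casimir computation. Let $E^{(i)}_{ac}$ be the matrix unit $E_{ac}$ acting on slot $i$. Invariance gives $\sum_i(E_{ac}^{(i)}-E_{ca}^{(i)})T=0$. Apply $E^{(1)}_{ca}$ and sum over $a$ and $c$ to get
\[
(m-1)T+\sum_{i=2}^M(\mathsf s_{1i}-\mathsf c_{1i}^*\mathsf c_{1i})T=0,
\]
where the isometry $\mathsf s_{1i}$ swaps slots $1$ and $i$. Now take the inner product with $T$.
\end{proof}

\subsection{Small overlaps}\label{sec:small}

Write $\by=r\bx+s\be$, where $s=\sqrt{1-r^2}$ and $\be\perp\bx$ is a unit vector. Call a function of $W$ \emph{tame} if it is locally Lipschitz and its gradient has polynomial growth. For such a function set $\|P\|_*:=\|P\|+\|\partial P\|$, where $\partial$ is the derivative in the entry $Q=\be^TW\be$. In this section $\epsilon>0$ is small, the constants $C$ do not depend on it, and
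\[
K:=\lfloor\epsilon^{5/2}N\rfloor.
\]
The next lemma says that at small overlaps, degrees above $K$ do not contribute to \eqref{eq:KR2}.

\begin{lem}\label{lem:small}
For any small enough $\epsilon$ there is $c(\epsilon)>0$ such that the following holds for large $N$. If $|r|\leq\epsilon$, $|t|,|t'|\leq\bar E\sqrt N$, and $P,P'$ are tame and invariant, then
\[
\Big|\cB_{r,t,t'}(P,P')-\sum_{d\leq K}\big\langle\psi_{\bx,d}(t,P),\psi_{\by,d}(t',P')\big\rangle\Big|\leq e^{-c(\epsilon)N}\|P\|_*\|P'\|_*.
\]
\end{lem}

\begin{proof}
Let $m=\lfloor\epsilon^2N\rfloor$ and abbreviate $\cB=\cB_{r,t,t'}$.

\emph{Step 1: polynomials of degree at most $m$.} Suppose that $P$ and $P'$ are such polynomials. Let $R$ be the rotation of the $(\bx,\be)$-plane which takes $\bx$ to $\by$, so that $\psi_{\by,d}=R^{\otimes pd}\psi_{\bx,d}$. Let $\Lambda$ multiply $\bx$ by $\epsilon^{1/2}$ and $\be$ by $\epsilon^{-1/2}$, and fix their orthogonal complement. Then
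\[
\Lambda^{-1}R\Lambda^{-1}=\begin{pmatrix}r/\epsilon&-s\\ s&r\epsilon\end{pmatrix}\oplus I
\]
has norm at most $2$, and so
\[
\big|\langle\psi_{\bx,d}(t,P),\psi_{\by,d}(t',P')\rangle\big|\leq2^{pd}\,\|\Lambda^{\otimes pd}\psi_{\bx,d}(t,P)\|\,\|\Lambda^{\otimes pd}\psi_{\bx,d}(t',P')\|.
\]
The map $\Lambda^{\otimes p}$ multiplies $U$ by $\epsilon^{p/2}$, the coordinate $g\cdot\be$ by $\epsilon^{(p-2)/2}$, and the rest of $g$ by $\epsilon^{(p-1)/2}$. It acts on $W$ as $\epsilon^{(p-2)/2}\Lambda^{\otimes2}$. Hence by \eqref{eq:product}, with $\vartheta=2^{p+1}$,
\begin{multline*}
\sum_d\vartheta^d\|\Lambda^{\otimes pd}\psi_{\bx,d}(t,P)\|^2\\
=\cM(\vartheta\epsilon^p,t)\,\cM(\vartheta\epsilon^{p-2},0)\,\cM(\vartheta\epsilon^{p-1},0)^{n-1}\sum_{l\leq m}(\vartheta\epsilon^{p-2})^l\|\Lambda^{\otimes2l}P_l\|^2,
\end{multline*}
where $P_l$ is viewed as an $O(n)$-invariant tensor in $(\bx^\perp)^{\otimes2l}$. On $\bx^\perp$ we have $\Lambda^2\leq I+\epsilon^{-1}\be\be^T$. Expanding the tensor power and applying Lemma \ref{lem:invariant}(i),
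\[
\|\Lambda^{\otimes2l}P_l\|^2\leq\big(1+\epsilon^{-1}\sqrt{2l/n}\big)^{2l}\|P_l\|^2\leq9^l\|P_l\|^2\qquad(l\leq m).
\]
If $9\vartheta\epsilon\leq1$, the Cauchy-Schwarz inequality now gives
\begin{equation}\label{eq:geom}
\sum_d2^d\big|\langle\psi_{\bx,d}(t,P),\psi_{\by,d}(t',P')\rangle\big|\leq Ce^{C\epsilon^3N}\|P\|\|P'\|.
\end{equation}

For $\tau\in[0,1]$, define $\cB^\tau$ like $\cB$, but with $(U_\by,g_\by,W_\by)$ computed from $\tau\bJ+\sqrt{1-\tau^2}\,\tilde\bJ$, where $\tilde\bJ$ is an independent copy of $\bJ$. For $\tau<1$, Bayes' formula shows that $\cB^\tau(P,P')$ is the integral of the Mehler kernel of $\cH$ against $\psi_\bx(t,P)\otimes\psi_\by(t',P')$. That is,
\[
\cB^\tau(P,P')=\sum_d\tau^d\langle\psi_{\bx,d}(t,P),\psi_{\by,d}(t',P')\rangle.
\]
Both sides are continuous at $\tau=1$: the left side because the conditioning vector stays non-degenerate, and the right side by \eqref{eq:geom}. So the identity holds at $\tau=1$. By \eqref{eq:geom}, the terms with $d>K$ sum to at most $C2^{-K}e^{C\epsilon^3N}\|P\|\|P'\|$ in absolute value. For small $\epsilon$ this is the required bound.

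\emph{Step 2: a change of measure.} Write $W=(G,Z,Q)$ as in Appendix \ref{sec:app}. We claim that for any tame $h$, invariant or not,
\begin{equation}\label{eq:change}
\E^{r,t,t'}h(W_\bx)^2\leq e^{C\epsilon^2N}\|h\|\,\|h\|_*.
\end{equation}
Under the conditioning, the three blocks are independent and $G$ is standard. By \eqref{eq:Z}, the density of $Z$ relative to the standard law is at most $\sigma_Z^{-(n-1)}\leq e^{C\epsilon^2N}$. By \eqref{eq:Q}, $Q\sim N(\upsilon z_0,1-\upsilon^2)$ for some $\upsilon\in[0,1]$ and $|z_0|\leq C\epsilon\sqrt N$. So the left side of \eqref{eq:change} is at most $e^{C\epsilon^2N}\varphi(z_0)$, where
\[
\varphi(z):=\E\,h\big(G,Z,\upsilon z+\sqrt{1-\upsilon^2}\,Q\big)^2
\]
with $G$, $Z$ and $Q$ standard. We have $\int\varphi\gamma=\|h\|^2$ and $\int|\varphi'|\gamma\leq2\|h\|\|\partial h\|$. Averaging $\varphi(z_0)=\varphi(z)+\int_z^{z_0}\varphi'$ over $z\in[-1,1]$ gives $\varphi(z_0)\leq Ce^{z_0^2/2}\int(\varphi+|\varphi'|)\gamma$. This proves \eqref{eq:change}.

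\emph{Step 3: the remainder.} For general $P$, write $P^\leq=\sum_{l\leq m}P_l$ and $P^>=P-P^\leq$. Both have $\|\cdot\|_*$-norm at most $\|P\|_*$. Since $K\leq m$, the sum in the lemma depends only on $P^\leq$ and $(P')^\leq$. By Step 1 and symmetry, it remains to bound $\cB(P^>,P')$ for tame invariant $P'$.

Let $\cO$ be the Mehler operator with correlation $r^{p-2}$, acting on the block $G$ only. It is a contraction and commutes with $\partial$. Under the conditioning, the blocks $G$ and $G'$ of $W_\bx$ and $W_\by$ have correlation $r^{p-2}$ and are independent of the other blocks. Thus
\[
\cB(P^>,P')=q_r(t,t')\,\E^{r,t,t'}\big\{(\cO P^>)(G',Z,Q)\,P'(W_\by)\big\}.
\]
By \eqref{eq:Sigma} and \eqref{eq:q}, $q_r(t,t')\leq e^{C\epsilon^2N}$. The Cauchy-Schwarz inequality and \eqref{eq:change} give
\[
|\cB(P^>,P')|\leq e^{C\epsilon^2N}\|\cO P^>\|^{1/2}\|P\|_*^{1/2}\|P'\|_*.
\]
On the $l$-th chaos, $\cO^2$ is the $l$-th tensor power of the map which multiplies the block $G$ by $r^{2p-4}$. That map is bounded above both by the identity and by $\epsilon^2I\otimes I+\be\be^T\otimes I+I\otimes\be\be^T$. For $l>m$, use the second bound on $m$ of the factors and the first on the rest. Expanding and applying Lemma \ref{lem:invariant}(i),
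\[
\|\cO P_l\|^2\leq\big(\epsilon^2+2\sqrt{m/n}\big)^m\|P_l\|^2\leq(3\epsilon)^m\|P_l\|^2.
\]
Hence $|\cB(P^>,P')|\leq e^{C\epsilon^2N}(3\epsilon)^{m/4}\|P\|_*\|P'\|_*$. For small $\epsilon$ the prefactor is exponentially small.
\end{proof}

\begin{cor}\label{cor:high}
For any small enough $\epsilon$ there is $\eta>0$ such that the following holds for large $N$. If
\begin{equation}\label{eq:H1}
B\subset[-\bar E,\bar E]\qquad\text{and}\qquad\E\Crt_N(B)\leq e^{\eta N}\E Y,
\end{equation}
then
\[
\frac1{\E Y}-e^{-\eta N}\leq\sum_{d>K}\|X_d\|^2\leq\frac3{\E Y}+e^{-\eta N}.
\]
\end{cor}

\begin{proof}
The sum equals $\E X^2-\sum_{d\leq K}\|X_d\|^2$, where $X_0=1$. Pairs with overlap $\pm1$ contribute between $1/\E Y$ and $2/\E Y$ to $\E X^2$, and the other pairs are counted by \eqref{eq:KR2}. By \eqref{eq:Xd},
\begin{equation}\label{eq:lowsum}
\sum_{d\leq K}\|X_d\|^2=\int\pi_N(dr)\iint\sum_{d\leq K}\langle\psi_{\bx,d}(t,F_t),\psi_{\by,d}(t',F_{t'})\rangle\,\gamma(t)\gamma(t')\,dt\,dt'.
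\end{equation}
Since $|\partial\chi|$ is bounded by the absolute value of a principal minor, \eqref{eq:det2} gives
\[
\int\|F_t\|_*\gamma(t)\,dt\leq N^C\frac{\E\Crt_N(B)}{\E Y}\leq N^Ce^{\eta N}.
\]
By Lemma \ref{lem:small}, the contributions of $|r|\leq\epsilon$ to \eqref{eq:KR2} and \eqref{eq:lowsum} differ by at most $N^Ce^{(2\eta-c(\epsilon))N}$. By Lemma \ref{lem:large}(ii), the contribution of $|r|>\epsilon$ to \eqref{eq:KR2} is between $0$ and $e^{(2\eta-c(\epsilon))N}(1+1/\E Y)$. Lastly, by \eqref{eq:product}, for $|t|\leq\bar E\sqrt N$ and small $\epsilon$,
\[
\sum_{d\leq K}\|\psi_{\bx,d}(t,P)\|^2\leq\epsilon^{-3K}\cM(\epsilon^3,t)\cM(\epsilon^3,0)^n\|P\|^2\leq e^{\epsilon^2N/4}\|P\|^2.
\]
As $\pi_N(|r|>\epsilon)\leq2e^{-\epsilon^2N/2}$, the contribution of $|r|>\epsilon$ to \eqref{eq:lowsum} is at most $N^Ce^{(2\eta-\epsilon^2/4)N}$ in absolute value. It remains to take $\eta$ small.
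\end{proof}

\subsection{Low degrees}\label{sec:low}

Let $\zeta:=\tr W/\sqrt n$. We show that the moments of $\zeta$ under $\P_\bx$ control all the low degrees.

\begin{lem}\label{lem:low}
Suppose that $B\subset[-\bar E,\bar E]$ and
\begin{equation}\label{eq:H2}
\E_\bx|\zeta|^q\leq(Lq)^{q/2}\qquad\text{for all integers }q\geq1.
\end{equation}
Then there is $C_L$, depending only on $p$ and $L$, such that
\[
\|X_d\|^2\leq(C_Ld/N)^{(p-2)d/2}\qquad\text{for }1\leq d\leq n/4.
\]
\end{lem}

\begin{proof}
In this proof constants may depend on $L$. For symmetric $A$, let $\Phi(A):=\cZ^{-1}\E\chi(A+W)$, and let $T_l(z):=\nabla^l\Phi(-zI)\in(\R^n)^{\otimes2l}$. This tensor is $O(n)$-invariant. Its slots come in $l$ pairs, and it is symmetric within each pair and among the pairs. For $t\in\sqrt NB$, the $l$-th chaos component of $F_t$ has norm $\|T_l(\kappa t)\|/\sqrt{l!}$.

Almost everywhere, $A\nabla\chi(A)=\chi(A)I$. Write $\partial_{ac}$ for the entries of $\nabla$. Gaussian integration by parts gives
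\[
\sum_{i}(\partial_{ai}+A_{ai})\partial_{ic}\Phi(A)=\delta_{ac}\Phi(A).
\]
For $l\geq2$, differentiate this $l-2$ times at $A=-zI$ to obtain
\begin{equation}\label{eq:loop}
\mathsf c\,T_l(z)=zT_{l-1}(z)+\mathcal A\,T_{l-2}(z).
\end{equation}
Here $\mathsf c$ contracts two slots from different pairs. The tensor $\mathcal AT$ is a combination of $2l-3$ terms, with constant coefficients in $[-1,1]$. Each term is a copy of $T$ times a Kronecker delta joining the slot $a$ to another slot, and that slot is different for different terms. Each term has squared norm $n\|T\|^2$, and two distinct terms have inner product at most $\|T\|^2$ in absolute value. Hence $\|\mathcal AT\|^2\leq2l(n+2l)\|T\|^2$.

Contracting the two slots of one pair of $T_l$ gives $-T_{l-1}'$. By Lemma \ref{lem:invariant}(ii), the $q$-th derivative in $z$ therefore satisfies
\begin{equation}\label{eq:casimir}
(n-2l)\|T_l^{(q)}\|^2\leq\|T_{l-1}^{(q+1)}\|^2+2(l-1)\|\mathsf c\,T_l^{(q)}\|^2.
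\end{equation}
Set $S(l,q):=\int_{\sqrt NB}\|T_l^{(q)}(\kappa t)\|\gamma(t)\,dt$, and $S=0$ if an argument is negative. Differentiate \eqref{eq:loop} $q$ times and insert the result in \eqref{eq:casimir}. For $l\geq1$ and $l+q\leq d$ this gives
\[
S(l,q)\leq C\Big\{\frac{S(l-1,q+1)}{\sqrt N}+\sqrt d\,S(l-1,q)+\frac{d^{3/2}}{\sqrt N}S(l-1,q-1)+d\,S(l-2,q)\Big\}.
\]
Also, $T_0^{(q)}(z)=(-\sqrt n)^q\cZ^{-1}\E\{\chi(W-zI)\He_q(\zeta)\}$. By \eqref{eq:H2}, there is $C_1\geq1$ such that $S(0,q)\leq n^{q/2}\E_\bx|\He_q(\zeta)|\leq(C_1\sqrt{Nd})^q$ for $q\leq d$. For $C_2$ a large multiple of $C_1$, induction on $l$ now yields
\[
S(l,q)\leq(C_2\sqrt d)^l(C_1\sqrt{Nd})^q\qquad\text{whenever }l+q\leq d.
\]

Let $\Psi_\bx^{ijl}$ be the $(i,j,l)$ term of \eqref{eq:product} with $P=F_t$, integrated against $\gamma(t)\,dt$. Taking $\tau=\sqrt{d/N}$ gives $\|\delta_j\|^2\leq\tau^{-j}\cM(\tau,0)^n\leq e^d(N/d)^{j/2}$. Since $d^i/i!\leq e^d$ for all $i$,
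\[
\|\Psi_\bx^{ijl}\|^2\leq\frac{(CN)^i}{i!}\,\|\delta_j\|^2\,\frac{S(l,0)^2}{l!}\leq C^d(N/d)^{i+j/2}.
\]
This tensor has exactly $a=(p-2)d+2i+j$ slots along $\bx$. By Lemma \ref{lem:invariant}(i), the projection of $X_d$ on such tensors has squared norm at most $\binom{pd}{a}(a/N)^{a/2}\|X_d\|^2\leq C^d(d/N)^{a/2}\|X_d\|^2$. Therefore, by \eqref{eq:Xd},
\[
\|X_d\|^2=\int\sum_{i+j+l=d}\langle X_d,\Psi_\bx^{ijl}\rangle\,d\bx\leq C^d(d/N)^{(p-2)d/4}\|X_d\|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:pfmain}

We first combine the two ranges of degrees, for general $\cI$. Given $L$, choose $\epsilon$ so small that Corollary \ref{cor:high} applies and $4eC_L\epsilon^{5/2}\leq1$. This fixes $\eta$. For $d\leq K$, each bound in Lemma \ref{lem:low} is then at most half the previous one. Hence \eqref{eq:H1} and \eqref{eq:H2} imply, for $d_0=1,2,3$ and with $C$ depending on $L$,
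\begin{equation}\label{eq:combined}
\frac1{\E Y}-e^{-\eta N}\leq\sum_{d\geq d_0}\|X_d\|^2\leq\frac3{\E Y}+CN^{-(p-2)d_0/2}.
\end{equation}

Now take $\cI=\{0,\ldots,n\}$ and $B\subset[-\bar E,\bar E]$, so that \eqref{eq:H1} is trivial. By \eqref{eq:detder}, for $h\in\R$ and $t\in\sqrt NB$,
\[
\E_\bx\{e^{h\zeta}\mid U=t\}=e^{h^2/2}\,\frac{D_n(\kappa t-h/\sqrt n)}{D_n(\kappa t)}\leq e^{C(1+h^2)}.
\]
Thus \eqref{eq:H2} holds with $L$ depending only on $p$. We apply \eqref{eq:combined} with $d_0=1$ for even $p$. For odd $p$ we have $X_1=0$ and take $d_0=2$. This proves \eqref{eq:main} for such $B$, whatever the value of the mean.

For general $B$ with $\E\Crt_N(B)\geq\frac12$, replace $B$ by $B\cap[-\bar E,\bar E]$. By Lemma \ref{lem:large}(i) and the bound just proved, this changes $1/\E Y$ by $O(e^{-cN})$, and changes $X$ by $O(e^{-cN})$ in $L^2$. So \eqref{eq:main} holds for $B$ as well. Finally, if $0<\E Y<\frac12$ then $\E X^2\geq1/\E Y>2$, because $Y$ is an integer. The last assertion of the theorem follows.\qed

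\subsection{The first two chaoses}\label{sec:two}

Decompose $\cH=\bigoplus_\ell\cH_\ell$, over $\ell=p-2j\geq0$, where $\cH_\ell$ corresponds to the spherical harmonics of degree $\ell$. These are inequivalent irreducible representations of $O(N)$, of dimension $N_\ell\sim N^\ell/\ell!$. Let $\bJ_\ell$ and $f_\ell$ be the components of $\bJ$ and $f$. By the Funk-Hecke formula,
\begin{equation}\label{eq:mu}
\mu_\ell:=\E f_\ell(\bx)^2=N_\ell\,\frac{p!}{2^jj!}\prod_{i=0}^{\ell+j-1}\frac1{N+2i}.
\end{equation}
For even $p$ we identify $\bJ_0$ with the standard Gaussian variable $f_0/\sqrt{\mu_0}$, and note that $\mu_0\sim(p-1)!!\,N^{-p/2}$.

Set $V:=U+\kappa\tr W$. Shifting $(U,W)$ by a multiple of $(1,\kappa I)$ leaves the Hessian unchanged. Hence, for any $B$, $\cI$ and $h\in\R$,
\begin{equation}\label{eq:laplace}
\E_\bx e^{hV/\sqrt N}=e^{h^2(1+\kappa^2n)/(2N)}\,\frac{\E Y(B-h/N,\cI)}{\E Y(B,\cI)}.
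\end{equation}

\begin{lem}\label{lem:two}
For even $p$, $X_1=\sqrt{\mu_0}\,(\E_\bx V)\,\bJ_0$. For any $p\geq3$, suppose that under $\P_\bx$,
\begin{equation}\label{eq:H3}
U/\sqrt N\to v\ \text{ in }L^2,\qquad\E_\bx V/\sqrt N\to v-w,\qquad\Var_\bx(V)/N\to\kappa^2.
\end{equation}
Then, with deterministic errors,
\[
N^{p/2-1}X_2=\sum_\ell\big(c_\ell(v,w)+o(1)\big)\frac{\|\bJ_\ell\|^2-N_\ell}{\sqrt{2N_\ell}}.
\]
\end{lem}

\begin{proof}
By invariance, $X_1$ is a multiple of $\bJ_0$, and by \eqref{eq:KR1} the coefficient is $\E_\bx\bJ_0$. The constant function $f_0$ is uncorrelated with the gradient and Hessian of $f$. So \eqref{eq:jet} gives $\E\{\bJ_0\mid U,g,W\}=\sqrt{\mu_0}\,V$, which proves the first claim.

Similarly, by Schur's lemma and \eqref{eq:KR1},
\[
X_2=\sum_\ell\frac{\alpha_\ell}{2N_\ell}\big(\|\bJ_\ell\|^2-N_\ell\big),\qquad\alpha_\ell:=\E_\bx\|\bJ_\ell\|^2-N_\ell=\E\langle\bJ_\ell,\mathcal C\bJ_\ell\rangle,
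\]
where $\mathcal C:=\E_\bx\{\bJ\bJ^T\}-I$. Let $W^\circ$ be the traceless part of $W$, which lies in a space of dimension $n^\circ=(n-1)(n+2)/2$. By $O(n)$-invariance, $\mathcal C$ has only three non-zero blocks. They are a $2\times2$ block on $(U,\zeta)$, the scalar $-1$ on $g$, and the scalar $(\E_\bx\|W^\circ\|^2-n^\circ)/n^\circ$ on $W^\circ$.

The function $f_\ell$ is an eigenfunction of the Laplacian with eigenvalue $-\omega$, where $\omega=\ell(\ell+N-2)$. Put $\theta=\omega/(pn)$, which tends to $\ell/p$. By \eqref{eq:jet} and Bochner's formula, the coordinates $(U^{(\ell)},g^{(\ell)},W^{(\ell)})$ of $\bJ_\ell$ satisfy
\[
\E\|g^{(\ell)}\|^2=\mu_\ell n\theta,\qquad\tr W^{(\ell)}=\kappa n(1-\theta)U^{(\ell)},\qquad\frac{\E\|(W^{(\ell)})^\circ\|^2}{n^\circ}=\frac{\mu_\ell\,\omega(\omega-n)}{p(p-1)n(n+2)}.
\]
It follows that
\begin{multline*}
\frac{\alpha_\ell}{\mu_\ell}=\E_\bx\big(U+\kappa\sqrt n(1-\theta)\zeta\big)^2-1-\kappa^2n(1-\theta)^2-n\theta\\
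+\frac{\omega(\omega-n)}{p(p-1)n(n+2)}\big(\E_\bx\|W^\circ\|^2-n^\circ\big).
\end{multline*}
By \eqref{eq:H3}, $\kappa\E_\bx\zeta\to-w$ and $\Var_\bx\zeta\to1$. Since $\chi$ is homogeneous of degree $n$, Gaussian integration by parts gives $\E_\bx\|W\|^2=n^\circ+1+n+\kappa\E_\bx\{U\tr W\}$. Hence $\E_\bx\|W^\circ\|^2-n^\circ=N(1-vw+o(1))$. Thus $\alpha_\ell/(N\mu_\ell)$ converges to the bracket in the definition of $c_\ell(v,w)$, and \eqref{eq:mu} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:clt}}

Take $B=(-\infty,u)$ and $\cI=\{0,\ldots,n\}$. The mean $\E Y$ is exponentially large. By \eqref{eq:combined} and the truncation used in Section \ref{sec:pfmain},
\begin{equation}\label{eq:remainder}
\|X-1-X_1-X_2\|^2=O\big(N^{-3(p-2)/2}\big).
\end{equation}

We check \eqref{eq:H3}. Under $\P_\bx$, the density of $U$ is proportional to the even function $\nu$, restricted to $\sqrt NB$. By \eqref{eq:complexity}, the strict monotonicity of $\Theta_p$ on $(-\infty,0]$ and the tail bound \eqref{eq:nu}, $U/\sqrt N\to v$ in $L^2$. By \eqref{eq:laplace}, the other two conditions hold provided that, for every $h\in\R$,
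\begin{equation}\label{eq:shift}
\frac{\E\Crt_N((-\infty,u-h/N))}{\E\Crt_N((-\infty,u))}\to e^{-h\Theta_p'(v)}.
\end{equation}
We also note that differentiating \eqref{eq:laplace} gives $\E_\bx V=-\nu(\sqrt Nu)/\E Y$.

To prove \eqref{eq:shift} we use the classical asymptotics of the GOE density, see \cite[Chapter 7]{Forrester} and \cite{FFG}. In the bulk, $N^{-1/2}\varrho_N(\sqrt Nx)\to\frac1\pi\sqrt{2-x^2}$ locally uniformly on $(-\sqrt2,\sqrt2)$. At the edge, $N^{-1/6}\varrho_N(-\sqrt{2N}+N^{-1/6}x)$ converges locally uniformly to a continuous function which is positive at $x=0$. There are three cases.

\emph{The case $u\geq0$.} If $u>0$, then $\nu(t)/\E Y$ is exponentially small for $t\geq\sqrt Nu/2$, by \eqref{eq:nu}. So \eqref{eq:shift} holds and $\E_\bx V$ is exponentially small. If $u=0$, the bulk asymptotics and \eqref{eq:nu} give \eqref{eq:shift}, and also
\[
\E_\bx V\to-\Big(\int_{-\infty}^0e^{-bt^2}dt\Big)^{-1}=-2\sqrt{b/\pi}.
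\]

\emph{The case $-E_\infty\leq u<0$.} By \eqref{eq:nu}, the numerator in \eqref{eq:shift} equals, up to a factor independent of $h$,
\[
\int_h^\infty e^{2buz-bz^2/N}\,\frac{\varrho_N(\kappa\sqrt Nu-\kappa z/\sqrt N)}{\varrho_N(\kappa\sqrt Nu)}\,dz.
\]
The ratio is at most $N$, and it tends to $1$ uniformly on $|z|\leq\log^2N$. Since $2bu=-\Theta_p'(u)<0$, we obtain \eqref{eq:shift}.

\emph{The case $u<-E_\infty$.} Let $z=\kappa\sqrt Nu'$, with $u'$ in a small neighborhood of $u$. We have $D_n'(z)=\E\{|\det(W-zI)|\tr(zI-W)^{-1}\}$. Outside an event of exponentially small probability, $N^{-1/2}\tr(zI-W)^{-1}$ is within any fixed distance of its limit $\kappa(u'+\sqrt{u'^2-E_\infty^2})$, by the large deviation principles for the spectrum \cite[Section 2.6]{AGZ}. By \eqref{eq:det2} and the Cauchy-Schwarz inequality, that event contributes an exponentially small multiple of $D_n(z)$ to both $D_n(z)$ and $D_n'(z)$. Thus, uniformly in $u'$,
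\[
N^{-1/2}(\log\nu)'(\sqrt Nu')\to-u'+\kappa^2\Big(u'+\sqrt{u'^2-E_\infty^2}\Big)=\Theta_p'(u').
\]
Energies below the neighborhood are negligible by \eqref{eq:complexity}, so \eqref{eq:shift} follows by dominated convergence.

Lemma \ref{lem:two} now applies. If $u<0$, then $c_p(v,w)$ is a positive multiple of $-u\Theta_p'(u)>0$. If $u\geq0$, then $v=w=0$ and $c_{p-2}(0,0)\neq0$. So $\mathcal V_p(v,w)>0$, and the variance formula follows from \eqref{eq:remainder} and the values of $\E_\bx V$ found above.

If $p$ is even and $u<0$, the Gaussian term $X_1$ dominates. In all other cases the term $\ell=0$ of $X_2$ is absent or has $c_0(v,w)=0$. The variable $X_1$ and the terms of $X_2$ with $\ell\geq1$ are independent, and the latter are asymptotically Gaussian since $N_\ell\to\infty$. This proves the central limit theorem.\qed

\subsection{Proof of Theorem \ref{thm:index}}

Take $B=\R$ and $\cI=\{k\}$. Replacing $f$ by $-f$ if needed, we may assume that $v\leq0$. The eigenvalue $\lambda_k$ in \eqref{eq:ABCk} converges to $v$ in probability, so $\E Y\geq e^{N\Theta_p(v)-o(N)}$. This is exponentially large. By the large deviation principle for the empirical spectral measure \cite{BAG}, $\P(\lambda_k>v+\delta)\leq e^{-c(\delta)N^2}$ for any $\delta>0$. By \eqref{eq:ABCk} and the bound $Y\leq p^{N+1}$, the $L^2$ norm of $\Crt_{N,k}((v+\delta,\infty))$ therefore decays faster than any exponential. Together with \eqref{eq:complexity} and \eqref{eq:nu}, this shows that $U/\sqrt N\to v$ in $L^2(\P_\bx)$. By \eqref{eq:laplace}, $V\sim N(0,1+\kappa^2n)$ under $\P_\bx$. Hence $X_1=0$, and \eqref{eq:H3} holds with $w=v$.

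Now replace $\R$ by $[-\bar E,v+\delta]$. By the above and Lemma \ref{lem:large}(i), this changes $Y$ by $O(e^{-cN})$ in $L^2$. The new law $\P_\bx$ is at most twice the old one, and under it $|U|\leq\bar E\sqrt N$. Since $\kappa\sqrt n\,\zeta=V-U$, condition \eqref{eq:H2} holds with $L$ independent of $\delta$. This fixes $\eta$. By \eqref{eq:complexity}, condition \eqref{eq:H1} holds once $\delta$ is small enough that $\Theta_p(v+\delta)-\Theta_p(v)<\eta$. So \eqref{eq:combined} applies to the truncated count, and \eqref{eq:remainder} follows for the original one.

Finally, a direct computation gives $c_\ell(v,v)=(1-v^2/p)\,c_\ell(0,0)$ for all $\ell$, and $1-v^2/p\geq(p-2)^2/p^2>0$. The theorem follows by applying Lemma \ref{lem:two} and \eqref{eq:remainder} to both $\Crt_{N,k}(\R)$ and $\Crt_N(\R)$.\qed

\appendix
\section{The conditional law at two points}\label{sec:app}

The conditional law of the two Hessians was computed in \cite[Lemma 13]{2nd}, see also \cite[Appendix A]{SZ}. We derive here, in our normalization, the parts used above.

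Let $\by=r\bx+s\be$ and $\be'=-s\bx+r\be$, where $s=\sqrt{1-r^2}>0$. Write $W_\bx=(G,Z,Q)$, where $G$ is the block on $\{\bx,\by\}^\perp$, $Z$ is the projection of $\sqrt2W_\bx\be$ on that space, and $Q=\be^TW_\bx\be$. Write $W_\by=(G',Z',Q')$ in the same way, using $\be'$. The variables at the two points fall into three independent groups, according to their number of slots in $\{\bx,\by\}^\perp$.

\begin{enumerate}
\item The matrices $G$ and $G'$ are GOE matrices with correlation $r^{p-2}$. The conditioning does not affect them.

\item The coordinates of $(g_\bx,g_\by,Z,Z')$ in $\{\bx,\by\}^\perp$ are i.i.d. In each coordinate, the correlations of $g_\by$ with $g_\bx$ and with $Z$ are $r^{p-1}$ and $\sqrt{p-1}\,r^{p-2}s$. So, conditionally,
\begin{equation}\label{eq:Z}
Z\sim N(0,\sigma_Z^2I),\qquad\sigma_Z^2=1-(p-1)r^{2p-4}\cG(r)^2.
\end{equation}

\item The remaining variables are determined by
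\[
\phi(\theta):=f(\cos\theta\,\bx+\sin\theta\,\be)=\sum_{j=0}^p\tbinom pj^{1/2}\xi_j\cos^{p-j}\theta\,\sin^j\theta,
\]
where $\xi\in\R^{p+1}$ is standard and $(\xi_0,\xi_1,\xi_2)=(U_\bx,g_\bx\cdot\be,Q)$. With $\theta_0=\arccos r$, we have $U_\by=\phi(\theta_0)$ and $g_\by\cdot\be'=\phi'(\theta_0)/\sqrt p$.
\end{enumerate}

Since $p\geq3$, Hermite interpolation shows that the covariance matrix $\Gamma$ of $(U_\bx,g_\bx\cdot\be,U_\by,g_\by\cdot\be')$ is invertible. Its off-diagonal entries are $\Gamma_{12}=\Gamma_{34}=0$ and
\[
\Gamma_{13}=r^p,\qquad\Gamma_{23}=-\Gamma_{14}=\sqrt p\,r^{p-1}s,\qquad\Gamma_{24}=a(r):=pr^p-(p-1)r^{p-2}.
\]
Gaussian regression gives the eigenvalues of $\Sigma(r)$ in the directions $(1,\pm1)$, and with them $\beta$:
\begin{equation}\label{eq:Sigma}
\Sigma_\pm=1\pm r^p-\frac{pr^{2p-2}s^2}{1\mp a(r)},\qquad\beta(r)=\frac{r^p-r^{2p-2}}{1-r^{2p-2}+(p-1)r^{p-2}s^2}.
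\end{equation}
Moreover, with $\bt=(t,t')$,
\begin{equation}\label{eq:q}
q_r(t,t')=\frac{\exp\{-\frac12\langle\bt,(\Sigma^{-1}-I)\bt\rangle\}}{(1-r^{2p-2})^{(N-2)/2}\sqrt{(1-a(r)^2)\Sigma_+\Sigma_-}}.
\end{equation}
On $[0,1)$ we have $1-a(r)^2\geq cs^2$, because $|a|<1$ there, $a(1)=1$ and $a'(1)>0$.

Suppose that $r\in[0,1)$. Under the conditioning, $\phi'(0)=\phi'(\theta_0)=0$. By Rolle's theorem, $|Q-\kappa t|=\frac\kappa p|\phi''(0)|\leq Cs\|\xi\|$. The conditional mean of $\xi$ has squared norm $\langle\bt,\Sigma^{-1}\bt\rangle$, and its conditional covariance is at most $I$. Also, $\sigma_Z^2$ is smooth on $[0,1]$ and vanishes at $1$. Hence
\begin{equation}\label{eq:neardiag}
\E^{r,t,t'}(Q-\kappa t)^2\leq Cs^2\big(1+\langle\bt,\Sigma^{-1}\bt\rangle\big),\qquad\sigma_Z^2\leq Cs^2.
\end{equation}

Suppose finally that $|r|\leq\epsilon$ with $\epsilon$ small, and that $|t|,|t'|\leq\bar E\sqrt N$. Then $\Gamma=I+O(\epsilon)$. The covariance of $Q$ with the four conditioning variables is $\mathbf k=(0,0,k_3,k_4)$, where
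\[
k_3=\tbinom p2^{1/2}r^{p-2}s^2,\qquad k_4=\sqrt{\tfrac{p-1}{2}}\;r^{p-3}s\,\big(2r^2-(p-2)s^2\big).
\]
In particular, $|k_3|\leq C\epsilon\|\mathbf k\|$. The conditional variance of $Q$ is $1-\upsilon^2$, where $\upsilon^2=\langle\mathbf k,\Gamma^{-1}\mathbf k\rangle\geq\|\mathbf k\|^2/2$. Its conditional mean is $\langle\mathbf k,\Gamma^{-1}(t,0,t',0)\rangle=k_3t'+O(\epsilon\sqrt N\|\mathbf k\|)$. Thus, conditionally,
\begin{equation}\label{eq:Q}
Q\sim N(\upsilon z_0,1-\upsilon^2)\qquad\text{for some }\upsilon\in[0,1]\text{ and }|z_0|\leq C\epsilon\sqrt N.
\end{equation}
The degenerate value $\upsilon=1$, which occurs for $p=3$, is allowed.

\end{document}
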